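\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=2cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{On the convergence of the AAA algorithm on an interval:\\ optimal rates for Markov functions and an analytic counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Near-best convergence of the AAA algorithm for rational approximation is proved for Markov functions on a real interval.
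The algorithm is analyzed in its original form, on a finite sample set and in exact arithmetic.
For $x^\alpha$ on $[0,1]$, $0<\alpha<1$, it reaches the error $\exp(-(2\pi+o(1))\sqrt{\alpha N})$ within $N$ steps from polynomially many samples, which is Stahl's optimal rate including the constant in the exponent.
The proof carries a strategy from adaptive sparse collocation over to nonlinear interpolation.
In the opposite direction, an analytic function is constructed for which, on suitable arbitrarily fine sample sets, AAA places a pole in the interval in arbitrarily many consecutive steps.
\end{abstract}

\paragraph{Keywords.} AAA algorithm, rational approximation, greedy algorithms, Markov functions, root-exponential convergence, spurious poles

\paragraph{AMS subject classifications:} 41A20, 41A21, 41A25, 65D15

\section{Introduction}\label{sec:intro}

Rational functions are far more efficient than polynomials near singularities.
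The classical examples are $|x|$ and $x^\alpha$, whose best rational approximations converge root-exponentially \cite{New64,Sta03}.
A standard tool for computing such approximations is the AAA algorithm of Nakatsukasa, S\`ete and Trefethen \cite{NST18}.
In each step it adds the sample point with the largest error to a set of interpolation nodes, called support points, and then fixes the remaining parameters by a linearized least-squares problem.

In experiments the result is usually close to the best approximation of the same degree.
For the continuum variant \cite{DNT24} applied to $\sqrt x$, even the optimal root-exponential rate is observed \cite{Huy26}.
Much less has been proved.
On a finite set the algorithm terminates simply because it eventually interpolates all data.
In their survey \cite[Section~2]{NT25}, Nakatsukasa and Trefethen call it ``the true theoretical challenge'' to show that, under appropriate assumptions, AAA finds near-best approximations.
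They also report that the algorithm is least reliable on real intervals, where poles may appear between the samples.

The closest earlier work is that of Denisov and Yattselev \cite{DY26}.
For Nevanlinna--Pick functions and P\'olya frequency series on an interval, they identify the AAA approximants for given support points and a given discretization as multipoint Pad\'e approximants, and they deduce convergence from the theory of the latter.
The speed of convergence then depends on where the interpolation points lie.
For $\sqrt x$ on $[1,\kappa]$ with large $\kappa$, for instance, interpolants of degree $n$ can converge as slowly as $\exp(-4n/\sqrt\kappa)$ or as fast as $\exp(-2\pi^2n/\log(16\kappa))$, approximately.
To our knowledge, it was not known where in this range the points chosen by AAA fall.

We show that they fall at the optimal end, and that the restriction to a class of functions is needed. With $E_n$ the best error of degree $n$, our results are the following.
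\begin{itemize}
\item For every Markov function and every sample set, the geometric mean of the AAA errors is bounded by that of the $E_n$, up to a polynomial factor. On sufficiently fine sample sets, \emph{every} iterate satisfies such a bound on the whole interval, with $E_{\lfloor(1-\delta)n\rfloor}$ in place of $E_n$ for any fixed $\delta\in(0,1)$ (Theorem~\ref{thm:markov}).
\item For functions such as $x^\alpha$ and $\log x$, a comparison with $E_n$ remains valid when the branch point is exponentially close to the samples (Theorem~\ref{thm:branch}). In particular, AAA attains Stahl's rate for $x^\alpha$ (Corollary~\ref{cor:stahl}).
\item There is an analytic function for which the number of steps needed to reach any given tolerance is not bounded uniformly in the sample set (Theorem~\ref{thm:counter}).
\end{itemize}

Our approach comes from the analysis of adaptive sparse collocation by Eigel, Ernst, Sprungk and Tamellini \cite{EEST22}, which builds on \cite{BPRR19}.
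They too face a greedy interpolation scheme with no orthogonality and no monotone error.
They do not try to prove that each step reduces the error.
Instead they combine a reliable indicator, a majorant for the indicators that holds for every possible history of the algorithm, and the selection of a maximum.
Algebraically growing stability constants are harmless because the majorant decays faster.
We keep this plan, but each ingredient has to be replaced.
Our indicator is a distance between columns of the Loewner kernel, which AAA never computes.
Summability is replaced by the determinant argument known from reduced basis methods \cite{BCD11,DPW13}.
The main new step is reliability, which we derive from a discrete orthogonality relation for the least-squares residual.
The counterexample takes from Buslaev \cite{Bus02} the idea of producing persistent spurious poles with a periodic continued fraction. He used it against the Baker--Gammel--Wills conjecture for Pad\'e approximants, first disproved by Lubinsky \cite{Lub03}.

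Sections~\ref{sec:prelim} and \ref{sec:aaa} are preparatory: the former introduces the function class and an abstract theorem on greedy selection, the latter the algorithm.
The main results are stated and discussed in Section~\ref{sec:main} and proved in Section~\ref{sec:proofs}.
Section~\ref{sec:conclusions} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

We first describe the functions to be approximated and recall the structure of their rational interpolants. We then state the abstract result behind our convergence proofs.

Throughout, $C,c>0$ denote absolute constants, which may change from line to line.
We write $\|\cdot\|_S$ for the maximum norm on $S$ and $\mc P_n$ for the polynomials of degree at most $n$.
For finite $S$ we set $\omega_S(x):=\prod_{s\in S}(x-s)$, and for $x,y>0$ we set $\chi(x,y):=\max\{x/y,y/x\}$.
The degree of a rational function $p/q$ in lowest terms is $\max\{\deg p,\deg q\}$.

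\subsection{Model Problem}

Let $\mu$ be a positive measure on $[0,\infty)$ with infinite support and $\int(1+t)^{-2}\,\d\mu(t)<\infty$. We call
\begin{equation}\label{eq:markov}
 f(x)=f(1)+\int\Big(\frac1{1+t}-\frac1{x+t}\Big)\d\mu(t),\qquad x\in\bbC\setminus(-\infty,0],\quad f(1)\in\bbR,
\end{equation}
a \emph{Markov function}. Its divided difference, or \emph{Loewner kernel}, is
\begin{equation}\label{eq:loewner}
 f[x,y]:=\frac{f(x)-f(y)}{x-y}=\int\frac{\d\mu(t)}{(x+t)(y+t)}.
\end{equation}
Up to sign, this class contains $\log x$, the powers $x^\alpha$ with $0<|\alpha|<1$, and all non-rational \emph{Stieltjes functions}. By a Stieltjes function we mean $H(x)=\int(x+t)^{-1}\d\nu(t)$ with a nonzero positive measure $\nu$ on $[0,\infty)$. Directly from this definition,
\begin{equation}\label{eq:stieltjes}
 -1\le \frac{xH'(x)}{H(x)}\le0\quad(x>0),\qquad cH(|\zeta|)\le|H(\zeta)|\le CH(|\zeta|)\quad(|\arg\zeta|\le1).
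\end{equation}

We approximate $f$ on $K=[a,b]$, where $a>0$ and $\kappa:=b/a\ge2$. The last condition can always be met by translating the variable.
The benchmark is
\[
 E_n:=\min\{\|f-r\|_K\colon r\text{ real rational of degree at most }n\}>0 .
\]
For the most prominent example the benchmark is known precisely.

\begin{theorem}[Stahl \cite{Sta03}]\label{thm:stahl}
For $0<\alpha<1$, the error of best uniform approximation to $x^\alpha$ on $[0,1]$ by real rational functions of degree at most $n$ is $(1+o(1))\,4^{1+\alpha}\sin(\pi\alpha)\,e^{-2\pi\sqrt{\alpha n}}$ as $n\to\infty$.
\end{theorem}

\paragraph{Barycentric interpolants}
For a set $Z=\{z_0,\dots,z_n\}$ of $n+1$ points and $0\neq w\in\bbR^{n+1}$ we define $d$, $q\in\mc P_n$, $r$ and $L$ by
\begin{equation}\label{eq:bary}
 d(x):=\sum_{j=0}^n\frac{w_j}{x-z_j}=\frac{q(x)}{\omega_Z(x)},\qquad
 r(x):=\frac1{d(x)}\sum_{j=0}^n\frac{w_jf(z_j)}{x-z_j},\qquad
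 L(x):=\sum_{j=0}^nw_jf[x,z_j].
\end{equation}
Then $qr\in\mc P_n$, and $L=d\,(f-r)$ is the \emph{linearized residual}.
Every rational function of degree at most $n$ that interpolates $f$ on $Z$ has this form.
The next result is classical. We include the short proof because its argument will be used a second time.

\begin{proposition}[cf.\ \cite{GL78}, {\cite[Section~6.1]{ST92}}]\label{prop:pade}
Let $Z\subset(0,\infty)$, and let $L$ vanish on a set $Y$ of $n$ positive numbers, which may intersect $Z$. After rescaling $w$, we have $q(x)=\prod_{i=1}^n(x+t_i)$ with distinct $t_i>0$, and there is a Stieltjes function $H$ with
\begin{equation}\label{eq:error}
 L=\frac{\omega_Y}{q}\,H,\qquad f-r=\frac{\omega_Z\,\omega_Y}{q^2}\,H .
\end{equation}
Moreover, $r(x)=r(\infty)-\sum_{i=1}^nc_i/(x+t_i)$ with all $c_i>0$.
\end{proposition}

\begin{proof}
By \eqref{eq:loewner}, $L(x)=-\int d(-t)(x+t)^{-1}\d\mu(t)$. Put
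\begin{equation}\label{eq:nu}
 \d\nu(t):=\frac{\d\mu(t)}{\prod_{z\in Z}(t+z)\prod_{y\in Y}(t+y)} .
\end{equation}
For $p\in\mc P_{n-1}$ the function $p(-t)/\omega_Y(-t)$ is a linear combination of the $(t+y)^{-1}$, $y\in Y$. Hence $\int q(-t)p(-t)\,\d\nu=0$.
So $q(-t)$ is an orthogonal polynomial of degree $n$ for $\nu$ and has $n$ simple positive zeros.
Next, for $x\notin Y$,
\[
 \frac{q(-t)}{\omega_Y(-t)(x+t)}-\frac{q(x)}{\omega_Y(x)(x+t)}
\]
is also such a linear combination. Integrating it against $d(-t)\,\d\mu$ gives \eqref{eq:error} with $H(x)=\int q(-t)^2(x+t)^{-1}\d\nu(t)$.

By \eqref{eq:error} we have $f[y,z]=r[y,z]=\sum_ic_i(y+t_i)^{-1}(z+t_i)^{-1}$ for $y\in Y$ and $z\in Z$.
Taking linear combinations, we see that for $p\in\mc P_{n-1}$ the integral $\int p(-t)^2\d\nu$ does not change if $\mu$ is replaced by $\sum_ic_i\delta_{t_i}$.
The choice $p(x)=q(x)/(x+t_i)$ yields $c_i>0$.
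\end{proof}

\subsection{Greedy Selection}

The three assumptions of the next theorem are modeled on those of the abstract convergence theorem in \cite{EEST22}. Its proof is the determinant argument of \cite{DPW13}.

\begin{theorem}[cf.\ \cite{EEST22,DPW13}]\label{thm:abstract}
Let $X$ be a finite set and $(\psi_x)_{x\in X}$ a family in a normed space. For $0\le j<J$ let $x_j\in X$ and $\mathsf e_j\colon X\to\bbR$, and define the indicators
\[
 \eta_j(x):=\dist\big(\psi_x,\spn\{\psi_{x_i}\colon i<j\}\big).
\]
Assume that for every $j<J$
\begin{enumerate}
\item the indicator is reliable at the selected point: $|\mathsf e_j(x_j)|\le\Lambda\,\eta_j(x_j)$;
\item there is a subspace $V_j$ of dimension at most $j$ with $\dist(\psi_x,V_j)\le g_j$ for all $x\in X$;
\item the selection is greedy: $|\mathsf e_j(x_j)|=\|\mathsf e_j\|_X$.
\end{enumerate}
Then
\[
 \prod_{j<J}\|\mathsf e_j\|_X\le(J\Lambda)^J\prod_{j<J}g_j .
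\]
\end{theorem}

\begin{remark}
The majorant $g_j$ does not depend on the selected points. A bound on a product usually says little about its last factors. In our application, however, $g_j$ is a multiple of $E_j$, and $E_j$ also bounds the errors from \emph{below}. The early factors therefore cancel, and this preserves the constants in the exponents.
\end{remark}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:abstract}}]
By the Hahn--Banach theorem there are functionals $\lambda_j$ of norm at most one with $\lambda_j(\psi_{x_i})=0$ for $i<j$ and $\lambda_j(\psi_{x_j})=\eta_j(x_j)$.
The matrix $T=(\lambda_j(\psi_{x_i}))_{j,i<J}$ is triangular, with determinant $\prod_j\eta_j(x_j)$.
Replacing each $\psi_{x_i}$ by a nearest element of $V_k$ produces a matrix of rank at most $k$ and changes each entry by at most $g_k$.
Hence the $(k+1)$st largest singular value of $T$ is at most $Jg_k$, and $\prod_j\eta_j(x_j)\le J^J\prod_kg_k$.
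Assumptions 1 and 3 finish the proof.
\end{proof}

\section{The AAA Algorithm}\label{sec:aaa}

Let $X\subset K$ be a set of $M$ sample points. Algorithm~\ref{alg:aaa} is the core algorithm of \cite{NST18}, indexed by the degree.
The initial constant $f_0$ is the mean of $f$ over $X$ in \cite{NST18} and zero in \cite{NT25}.
Our positive results hold for any choice of $z_0$ and any way of breaking ties.
In practice the loop is stopped once $\eps_n$ falls below a tolerance.

\begin{algorithm}[ht]
\caption{AAA algorithm of Nakatsukasa, S\`ete and Trefethen \cite{NST18}}\label{alg:aaa}
\begin{algorithmic}[1]
\STATE Choose $z_0\in X$ maximizing $|f-f_0|$
\FOR{$n=0,1,2,\dots$ with $2n+2\le M$}
\STATE Set $Z_n:=\{z_0,\dots,z_n\}$, $X_n:=X\setminus Z_n$ and $A:=(f[y,z])_{y\in X_n,\,z\in Z_n}$
\STATE Choose $w$ minimizing $\|Aw\|_2$ subject to $\|w\|_2=1$
\STATE Define $r_n$ by \eqref{eq:bary}, and set $e_n:=f-r_n$ and $\eps_n:=\|e_n\|_{X_n}$
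\STATE Choose $z_{n+1}\in X_n$ with $|e_n(z_{n+1})|=\eps_n$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\paragraph{Additional interpolation points}
For Markov functions the least-squares step produces $n$ further interpolation points. This fact is due to Denisov and Yattselev. We prove it here because we also need the dual statement.

\begin{proposition}[cf.\ \cite{DY26}]\label{prop:structure}
Let $f$ be a Markov function. In step $n$ of Algorithm~\ref{alg:aaa}, the vector $w$ is unique up to sign and has no zero entry, and $L$ vanishes on a set $Y\subset K$ of $n$ points. Moreover,
\[
 \phi(x):=\sum_{y\in X_n}L(y)f[x,y]
\]
vanishes on a set $\widetilde Z$ of $n$ points that strictly interlace $Z_n$.
\end{proposition}

\begin{proof}
Order $X_n$ and $Z_n$ increasingly. By \eqref{eq:loewner} and Andr\'eief's identity, each minor of $A$ is the integral of a product of two Cauchy determinants of equal sign. It is positive because $\mu$ has infinite support.
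By the Cauchy--Binet formula, all minors of $A^\top A$ are positive too.

We use two facts about matrices with positive minors \cite[Chapters~3 and~5]{Pin10}. They do not increase the number of sign changes of a vector. If they are square, then their smallest eigenvalue is positive and simple, and its eigenvector strictly alternates in sign.
Thus $w$ alternates, and so does $\phi|_{Z_n}=A^\top Aw$, which gives $\widetilde Z$.
Since $A^\top(Aw)$ has $n$ sign changes, $Aw=L|_{X_n}$ has at least $n$, which gives $Y$.
\end{proof}

Hence Proposition~\ref{prop:pade} applies to every $r_n$. In particular, all poles of $r_n$ are negative and $\eps_n=\|e_n\|_X$.

\paragraph{Sample sets}
To control the error between the samples, $X$ must be fine enough.
We call $X$ \emph{$N$-dense} if every closed subinterval of $[\log a,\log b]$ of length $c_0N^{-3}$ contains a point of $\log X$.
Here $c_0\le1/12$ is an absolute constant, fixed in Lemma~\ref{lem:norming}.
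For example, $CN^3\log\kappa$ logarithmically spaced points are $N$-dense, and so are $C\kappa N^3$ equispaced points.
Every $N$-dense set has $M\ge\max\{2N,\log\kappa\}$.

\section{Near-Best Convergence and Its Limits}\label{sec:main}

Our first main result requires nothing of $\mu$ beyond the assumptions in \eqref{eq:markov}.

\begin{theorem}[Near-best convergence of Algorithm \ref{alg:aaa}]\label{thm:markov}
Let $f$ be a Markov function.
\begin{enumerate}
\item For every sample set $X\subset K$ and every $1\le N\le M/2$,
\begin{equation}\label{eq:mean}
 \Big(\prod_{n<N}\frac{\eps_n}{E_n}\Big)^{1/N}\le C\kappa^4N^7\sqrt M .
\end{equation}
\item If $X$ is $(n+1)$-dense, then
\begin{equation}\label{eq:each}
 \|f-r_n\|_K\le(\kappa M)^{Cn/m}\,E_{n-m}\qquad\text{for all integers }1\le m\le n .
\end{equation}
\end{enumerate}
\end{theorem}

Suppose, for instance, that $f$ and $K$ are fixed, that $E_n=O(e^{-\beta n})$, and that $M$ grows polynomially in $n$.
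Then \eqref{eq:each} with $m\approx\sqrt{n\log n}$ gives
\[
 \|f-r_n\|_K\le\exp\big(-\beta n+O(\sqrt{n\log n})\big).
\]
So AAA converges with the same exponent as best approximation.

A branch point at the end of the interval is harder. To resolve it one needs $\log\kappa\approx\sqrt N$, and then the powers of $\kappa$ above destroy the root-exponential rate.
They can be removed if $\mu$ has mass on every scale, in the sense that for some $\gamma>0$
\begin{equation}\label{eq:thick}
 \d\mu(t)\ge\gamma\,tf'(t)\,\d t\qquad\text{on }[a/2,2b].
\end{equation}
This holds on every $K$ for $\log x$ with $\gamma=1$, and for $x^\alpha/\alpha$, $0<|\alpha|<1$, with $\gamma=\sin(\pi\alpha)/(\pi\alpha)$.

\begin{theorem}[Convergence near a branch point]\label{thm:branch}
For every $\gamma>0$ there is a constant $B_\gamma$ with the following property.
Let $f$ be a Markov function satisfying \eqref{eq:thick}, let $X$ be $N$-dense, and put $D:=\lceil B_\gamma\log\kappa\rceil$. Then
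\begin{equation}\label{eq:branch}
 \Big(\min_{n<N}\|f-r_n\|_K\Big)^{m+D}\le M^{CN}\,E_0^{\,D}\,E_{N-m-D}^{\,m}\qquad\text{for all integers }1\le m\le N-2D .
\end{equation}
\end{theorem}

\begin{corollary}[AAA attains Stahl's rate]\label{cor:stahl}
Let $f(x)=x^\alpha$ with $0<\alpha<1$, and let $A_0>0$. There are $C_1$ and $N_1$, depending only on $\alpha$ and $A_0$, such that the following holds for $N\ge N_1$.
If $e^{-A_0\sqrt N}\le a\le e^{-2\pi\sqrt{N/\alpha}}$ and $X\subset[a,1]$ is $N$-dense with $M\le N^{A_0}$, then
\[
 \min_{n<N}\|x^\alpha-r_n\|_{[0,1]}\le\exp\Big(-2\pi\sqrt{\alpha N}+C_1N^{1/4}\sqrt{\log N}\Big).
\]
\end{corollary}

One may take $N^4$ logarithmically spaced points in $[e^{-2\pi\sqrt{N/\alpha}},1]$.
By Theorem~\ref{thm:stahl}, no method can improve the constant $2\pi\sqrt\alpha$.
The minimum over $n$ is the quantity that governs the stopping test. With $N$ matched to the tolerance $\eps$, the algorithm stops at a degree of at most $(1+o(1))\log^2(1/\eps)/(4\pi^2\alpha)$, which is asymptotically the smallest degree at which accuracy $\eps$ is possible on $[0,1]$.

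For Markov functions, Proposition~\ref{prop:structure} excludes poles in $K$ for every sample set.
One might hope that for general analytic functions bad poles are at least transient, since the greedy step tends to place the next support point beside them. This is false.

\begin{theorem}[Failure for an analytic function]\label{thm:counter}
There are a compact interval $K\subset\bbR$ and a function $f$, real on $K$ and holomorphic near $K$, with the following property.
For every $N\ge1$ and every finite $X^0\subset K$ there is a finite set $X$ with $X^0\subset X\subset K$ on which Algorithm~\ref{alg:aaa}, with either initialization, yields
\[
 \eps_n\ge N\quad\text{and a pole of $r_n$ in $K$}\qquad\text{for all }n=1,\dots,N .
\]
\end{theorem}

Here a pole at a sample point counts as an infinite error. Since $f$ is analytic, its best errors $E_n$ decay geometrically.

\subsection{Extensions of Theorem \ref{thm:markov}}

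\paragraph{Scaled least-squares problems}
Some implementations rescale the columns of $A$, see \cite{NT25}.
Positive diagonal scalings preserve the signs of all minors, so column scaling does not affect our proofs.
If the squared residual at $y$ is given a weight $\varpi_y>0$, then all sums over $X_n$ carry these weights.
The only change in the estimates is that $M$ is replaced by $\sum_y\varpi_y/\min_y\varpi_y$ in Lemma~\ref{lem:stable}, and hence in the theorems.

\paragraph{Singularities on both sides}
Let $f$ be a non-rational holomorphic self-map of the upper half-plane that is real analytic on the closure of a bounded open interval $I\supset K$. An example is $\tan x$ with $K\subset(-\pi/2,\pi/2)$.
Let $\varphi$ be an increasing M\"obius map of $(0,\infty)$ onto $I$.
By the Nevanlinna representation, $f\circ\varphi$ has the form \eqref{eq:markov}, and
\[
 f[\varphi(x),\varphi(y)]=\frac{(f\circ\varphi)[x,y]}{\sqrt{\varphi'(x)\varphi'(y)}} .
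\]
So AAA for $f$ is a scaled AAA for $f\circ\varphi$. Theorem~\ref{thm:markov} therefore holds for $f$, with constants (including $c_0$) depending on $I$ and $K$, and with density measured in the variable $\varphi^{-1}$.

\subsection{Computational Considerations}

The results concern the algorithm as published, but they are asymptotic, and three limitations should be kept in mind.
\begin{enumerate}
\item We have not optimized the polynomial factors or the density condition. Both are much more pessimistic than the experiments in \cite{NST18,NT25}, and we report no new experiments.
\item Rounding errors, and the spurious poles they cause, are not covered.
\item The sample sets in Theorem~\ref{thm:counter} contain very large clusters. The theorem rules out guarantees that are uniform over all sufficiently fine sample sets. It says nothing about equispaced or Chebyshev points.
\end{enumerate}

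\section{Proofs of Theorems \ref{thm:markov}, \ref{thm:branch} and \ref{thm:counter}}\label{sec:proofs}

The proofs of Theorems~\ref{thm:markov} and~\ref{thm:branch} share six auxiliary results.
Let $f$ be a Markov function, fix $N\le M/2$, and put
\[
 \theta:=N^{-2},\qquad U:=\{e^s\colon s\in\bbC,\ \dist(s,[\log a,\log b])\le\theta\},\qquad\Gamma:=\partial U .
\]
Then $|\arg\zeta|\le1$ on $U$, and
\begin{equation}\label{eq:geometry}
 |\zeta-y|\ge c\,\theta\,(|\zeta|+y)\quad(\zeta\in\Gamma,\ y\in K),\qquad\oint_\Gamma\frac{|\d\zeta|}{|\zeta|}\le C\log\kappa .
\end{equation}
We shall apply Theorem~\ref{thm:abstract} in the space $C(\Gamma)$ to the family
\[
 \psi_x(\zeta):=x\,f[\zeta,x],\qquad x\in X .
\]

The first lemma compares norms on $U$, $K$ and $X$.
Let $\mc E_N$ be the set of products $RH$, where $R$ is rational of degree at most $2N$ with all poles in $(-\infty,0]\cup\{\infty\}$, and $H$ is a Stieltjes function or $H\equiv1$.

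\begin{lemma}\label{lem:norming}
Every $G\in\mc E_N$ satisfies $\|G\|_U\le C\|G\|_K$.
If $c_0$ is small enough, $X$ is $N$-dense and $Z\subset X$ has at most $N$ points, then $\|G\|_K\le2\|G\|_{X\setminus Z}$.
\end{lemma}

\begin{proof}
Given $\zeta\in U$, choose $I=[s,2s]\subset K$ containing a point $y$ with $|\log\zeta-\log y|\le\theta$.
For $t\in[0,\infty]$, the M\"obius map $x\mapsto\frac{(x-s)(2s+t)}{s(x+t)}$ sends $I$ to $[0,1]$, sends $-t$ to $\infty$, and sends $\zeta$ to a point within $C\theta$ of $[0,1]$.
Hence the Green function of the complement of $I$ with pole at $-t$ is at most $C\sqrt\theta=C/N$ at $\zeta$.
By the maximum principle, $\log|R(\zeta)|-\log\|R\|_I$ is at most the sum of these Green functions over the poles of $R$, which is at most $C$.
Together with \eqref{eq:stieltjes} this proves the first claim.

By Cauchy's estimate, $G\circ\exp$ is then Lipschitz on $\log K$ with constant $C\|G\|_K/\theta$.
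Each subinterval of $\log K$ of length $3c_0\theta$ contains at least $N+1$ points of $\log X$, hence a point of $\log(X\setminus Z)$.
We fix $c_0\le 1/12$ so that $3c_0C\le1/2$.
\end{proof}

By \eqref{eq:error}, $e_n\in\mc E_N$ for $n<N$. For $N$-dense $X$ we thus have
\begin{equation}\label{eq:lower}
 E_n\le\|e_n\|_K\le2\eps_n,\qquad\|e_n\|_U\le C\eps_n\qquad(n<N).
\end{equation}
Next we obtain the majorant. It rests on the well-known fact that the Loewner kernel of a rational function of degree $j$ has rank $j$, cf.\ \cite{AA86}.

\begin{lemma}\label{lem:majorant}
For each $j<N$ there is a subspace $V_j\subset C(\Gamma)$ of dimension at most $j$ with $\dist(\psi_x,V_j)\le CN^2E_j$ for all $x\in X$.
\end{lemma}

\begin{proof}
Let $r^*=p^*/q^*$, in lowest terms, attain $E_j$, and let $i\le j$ be its degree.
By Chebyshev's alternation theorem, $f-r^*$ equioscillates in at least $i+j+2$ points, so it has at least $2i+1$ zeros in $K$.
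Proposition~\ref{prop:pade} shows that $f-r^*\in\mc E_N$, and Lemma~\ref{lem:norming} gives $\|f-r^*\|_U\le CE_j$.
The functions $x\,r^*[\cdot,x]$ lie in $V_j:=\mc P_{i-1}/q^*$.
By \eqref{eq:geometry}, $\|x\,(f-r^*)[\cdot,x]\|_\Gamma\le CE_j/\theta$.
\end{proof}

The remaining four lemmas lead to reliability. We start with two classical facts on zeros of orthogonal polynomials.
Fix $n\ge1$. Let $\nu$ be a positive measure on $[0,\infty)$ with infinite support and finite moments up to order $2n-1$.
We denote by $\mc N_\nu(s)$ the number of zeros in $[0,s]$ of its monic orthogonal polynomial of degree $n$.

\begin{lemma}[{cf.\ \cite[Sections~3.3 and~6.12]{Sze75}}]\label{lem:zeros}
Let $\nu_0$ and $\nu_1=\varphi\nu_0$ be two such measures, with $\varphi>0$.
If $\varphi$ is nondecreasing, then $\mc N_{\nu_1}\le\mc N_{\nu_0}$.
If $\varphi(t)=t+a$, then also $\mc N_{\nu_0}\le\mc N_{\nu_1}+1$.
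\end{lemma}

\begin{proof}
Let $P_\tau$ be the orthogonal polynomial of $\nu_\tau:=(1-\tau)\nu_0+\tau\nu_1$, with zeros $t_i(\tau)$.
Differentiate $\int P_\tau p\,\d\nu_\tau=0$ with respect to $\tau\in(0,1)$ for fixed $p\in\mc P_{n-1}$, and then put $p=P_\tau/(t-t_i)$. This gives
\[
 t_i'(\tau)\int p^2\,\d\nu_\tau=\int(t-t_i)\big(u(t)-u(t_i)\big)\,p^2\,\d\nu_\tau,\qquad u:=\frac{\varphi-1}{1-\tau+\tau\varphi}.
\]
Since $u$ is nondecreasing, $t_i'\ge0$, which is the first claim.

Now let $\varphi(t)=t+a$, and let $s_i$ and $\beta_i>0$ be the nodes and weights of the $n$-point Gauss rule for $\nu_0$.
Then $\sum_i\beta_i(s_i+a)P_1(s_i)p(s_i)=0$ for all $p\in\mc P_{n-2}$.
So the values $P_1(s_i)$ either all vanish or strictly alternate, and the second claim follows.
\end{proof}

For the next three lemmas we fix a step $n<N$ of Algorithm~\ref{alg:aaa}. We take $L$, $Y$, $q$, $H$ from Propositions~\ref{prop:pade} and~\ref{prop:structure} and set
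\[
 \rho:=\omega_Y/q,\qquad\text{so that}\qquad L=\rho H,\qquad e_n=\rho\,\omega_{Z_n}H/q .
\]
The key observation is that $\rho$ is an orthogonal rational function on $X_n$ for a weight that varies slowly, \emph{whatever the support points are}.

\begin{lemma}\label{lem:orth}
There is a function $h\colon(0,\infty)\to(0,\infty)$ with $h(y)\le\chi(x,y)^2h(x)$ for all $x,y>0$ and
\begin{equation}\label{eq:orth}
 \sum_{y\in X_n}h(y)\,\rho(y)\,\frac{p(y)}{q(y)}=0\qquad\text{for all }p\in\mc P_{n-1}.
\end{equation}
\end{lemma}

\begin{proof}
For $n=0$ take $h\equiv1$. Let $n\ge1$ and put $\Delta(t):=\sum_{y\in X_n}L(y)/(y+t)$, a nonzero rational function.
The function $\phi(x)=\int\Delta(t)(x+t)^{-1}\d\mu(t)$ of Proposition~\ref{prop:structure} vanishes on $\widetilde Z$. Therefore
\begin{equation}\label{eq:dual}
 \int\Delta(t)\,p(t)\,\frac{\d\mu(t)}{\prod_{z\in\widetilde Z}(t+z)}=0\qquad(p\in\mc P_{n-1}).
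\end{equation}
It follows that $\Delta$ changes sign at least $n$ times on $(0,\infty)$.
Choose $n$ distinct positive zeros $\tilde t_i$ of $\Delta$ and put $\tilde q(x):=\prod_i(x+\tilde t_i)$.
By partial fractions, $\sum_yL(y)p(y)/\tilde q(y)=0$ for $p\in\mc P_{n-1}$. This is \eqref{eq:orth} with
\[
 h:=Hq/\tilde q .
\]

It remains to compare $q$ with $\tilde q$. For $t>0$ different from the $\tilde t_i$, the function
\[
 y\mapsto\frac{\omega_Y(y)}{\tilde q(y)(y+t)}-\frac{\omega_Y(-t)}{\tilde q(-t)(y+t)}
\]
is a linear combination of the $(y+\tilde t_i)^{-1}$. We multiply it by $L(y)$, sum over $X_n$, and use $L\omega_Y/\tilde q=h\rho^2$. The result is
\[
 \Delta(t)=\frac{\tilde q(-t)}{\omega_Y(-t)}\,H_1(t),\qquad H_1(t):=\sum_{y\in X_n}\frac{h(y)\rho(y)^2}{t+y}.
\]
Recall that $q(-t)$ is the orthogonal polynomial of degree $n$ for the measure $\nu$ in \eqref{eq:nu}.
By \eqref{eq:dual}, $\tilde q(-t)$ is the one for
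\[
 \tilde\nu:=\frac{H_1}{H_0}\,\nu,\qquad H_0(t):=\frac{\prod_{z\in\widetilde Z}(t+z)}{\prod_{z\in Z_n}(t+z)} .
\]
Since $\widetilde Z$ interlaces $Z_n$, the function $H_0$ is, like $H_1$, a positive combination of terms $(t+y)^{-1}$ with $y\in[a,b]$.
Thus $H_1/H_0$ is bounded, $(t+a)H_i(t)$ is nondecreasing, and $(t+b)H_i(t)$ is nonincreasing, for $i=0,1$.
In particular, $\tilde\nu/(t+b)$ has a nondecreasing density with respect to $\nu/(t+a)$. Lemma~\ref{lem:zeros} gives
\[
 \mc N_{\tilde\nu}\le\mc N_{\tilde\nu/(t+b)}\le\mc N_{\nu/(t+a)}\le\mc N_\nu+1 .
\]
The roles of $\nu$ and $\tilde\nu$ can be exchanged, so $|\mc N_\nu-\mc N_{\tilde\nu}|\le1$. Consequently, for $y>0$,
\[
 \Big|\frac{yq'(y)}{q(y)}-\frac{y\tilde q'(y)}{\tilde q(y)}\Big|
 =\Big|\int_0^\infty\big(\mc N_\nu-\mc N_{\tilde\nu}\big)(s)\,\frac{y\,\d s}{(y+s)^2}\Big|\le1 .
\]
With \eqref{eq:stieltjes} we obtain $|yh'(y)/h(y)|\le2$, and integration completes the proof.
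\end{proof}

Orthogonality prevents $\rho$ from being much smaller on $\Gamma$ than on the samples.

\begin{lemma}\label{lem:stable}
For $x\in X_n$ and $\zeta\in\Gamma$ we have
\begin{equation}\label{eq:stable1}
 |\rho(x)|\le C\kappa^2\,\theta^{-1}\sqrt M\,|\rho(\zeta)| .
\end{equation}
If $r_n$ has two poles in $[-2x,-x/2]$, then also
\begin{equation}\label{eq:stable2}
 |\rho(x)|\le C\chi(x,|\zeta|)^2\,\theta^{-1}\sqrt M\,|\rho(\zeta)| .
\end{equation}
\end{lemma}

\begin{proof}
Let $u\in\mc P_n/q$ be real with $u(\zeta)\ne0$. The function $y\mapsto\big(u(\zeta)\rho(y)-\rho(\zeta)u(y)\big)/(y-\zeta)$ lies in $\mc P_{n-1}/q$. So \eqref{eq:orth} gives
\begin{equation}\label{eq:second}
 u(\zeta)\sum_{y\in X_n}\frac{h(y)\rho(y)^2}{y-\zeta}=\rho(\zeta)\sum_{y\in X_n}\frac{h(y)\rho(y)u(y)}{y-\zeta}.
\end{equation}
Put $S^2:=\sum_yh(y)\rho(y)^2/|y-\zeta|^2$.
Since $K$ is convex, there is a unimodular $\xi$ with $\operatorname{Re}\big(\bar\xi(y-\zeta)\big)\ge\dist(\zeta,K)$ for all $y\in K$.
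Hence the sum on the left of \eqref{eq:second} has modulus at least $\dist(\zeta,K)\,S^2$.
The sum on the right has modulus at most $S\,(\sum_yh(y)u(y)^2)^{1/2}$.
Moreover, $S\ge\sqrt{h(x)}\,|\rho(x)|/|x-\zeta|$, and \eqref{eq:geometry} gives $|x-\zeta|\le C\theta^{-1}\chi(x,|\zeta|)\dist(\zeta,K)$.
With the bound on $h$ we arrive at
\[
 |\rho(x)|\le C\,\frac{\chi(x,|\zeta|)}{\theta\,|u(\zeta)|}\Big(\sum_{y\in X_n}\chi(x,y)^2u(y)^2\Big)^{1/2}|\rho(\zeta)| .
\]
The choice $u\equiv1$ proves \eqref{eq:stable1}.
If $-t$ and $-t'$ are two poles in $[-2x,-x/2]$, we take $u(y)=xy/((y+t)(y+t'))$.
Then $0<u(y)\le4/\chi(x,y)$ for $y>0$ and $|u(\zeta)|\ge1/(9\chi(x,|\zeta|))$, which proves \eqref{eq:stable2}.
\end{proof}

Finally, we bound the nonlinear error by a distance in $C(\Gamma)$.

\begin{lemma}\label{lem:repr}
Let $Z^\circ\subset Z_n$ consist of $2k+1$ points and put $v(\zeta):=\zeta^k/\omega_{Z^\circ}(\zeta)$. Then, for $x\in X_n$,
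\[
 |e_n(x)|\le C\log\kappa\;\max_{\zeta\in\Gamma}\Big|\frac{\rho(x)}{\rho(\zeta)}\,\frac{\zeta v(\zeta)}{xv(x)}\Big|\;
 \dist\big(\psi_x,\spn\{\psi_z\colon z\in Z_n\setminus Z^\circ\}\big).
\]
\end{lemma}

\begin{proof}
The function $G:=ve_n/\rho=\zeta^k\omega_{Z_n\setminus Z^\circ}H/q$ is holomorphic near $U$ and vanishes on $Z_n\setminus Z^\circ$. For $z\in K$ we split
\[
 \frac{v(\zeta)}{\rho(\zeta)}f[\zeta,z]=\frac{G(\zeta)}{\zeta-z}+\frac{v(\zeta)}{\omega_Y(\zeta)}\Big(q(\zeta)\,r_n[\zeta,z]-\frac{q(\zeta)\,e_n(z)}{\zeta-z}\Big).
\]
Since $q\,r_n[\cdot,z]\in\mc P_{n-1}$, the last term is rational in $\zeta$, has all its poles in $K$, and is $O(\zeta^{-2})$ at infinity. Its integral over $\Gamma$ therefore vanishes.
By Cauchy's formula, the functional
\[
 \lambda(g):=\frac{\rho(x)}{xv(x)}\,\frac1{2\pi i}\oint_\Gamma\frac{v(\zeta)}{\rho(\zeta)}\,g(\zeta)\,\d\zeta
\]
satisfies $\lambda(\psi_z)=\rho(x)\,zG(z)/(xv(x))$.
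This equals $e_n(x)$ for $z=x$ and zero for $z\in Z_n\setminus Z^\circ$.
Bounding the norm of $\lambda$ by means of \eqref{eq:geometry} proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:markov}}

\begin{proof}
We apply Theorem~\ref{thm:abstract} with $J=N$, $\mathsf e_n=e_n$ and $x_n=z_{n+1}$. The indicators are
\[
 \eta_n(x)=\dist\big(\psi_x,\spn\{\psi_{z_1},\dots,\psi_{z_n}\}\big).
\]
The third assumption holds by construction, and the second holds with $g_j=CN^2E_j$ by Lemma~\ref{lem:majorant}.
For the first, we use Lemma~\ref{lem:repr} with $Z^\circ=\{z_0\}$. By \eqref{eq:geometry},
\[
 \Big|\frac{\zeta v(\zeta)}{xv(x)}\Big|=\frac{|\zeta|\,|x-z_0|}{|\zeta-z_0|\,x}\le\frac{C\kappa}\theta .
\]
Together with \eqref{eq:stable1} this gives
\begin{equation}\label{eq:reliable}
 |e_n(x)|\le C\kappa^4N^4\sqrt M\,\eta_n(x)\qquad(n<N,\ x\in X_n).
\end{equation}
Theorem~\ref{thm:abstract} now yields \eqref{eq:mean}.

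For the second part let $N=n+1$, and denote the right-hand side of \eqref{eq:mean} by $\Lambda_1\le(\kappa M)^C$.
By \eqref{eq:lower} we may cancel the factors with index below $n-m$, which leaves
\[
 \prod_{k=n-m}^n\eps_k\le(2\Lambda_1)^{n+1}E_{n-m}^{\,m+1}.
\]
Since $(n+1)/(m+1)\le n/m$, some $k\le n$ satisfies $\eps_k\le(2\Lambda_1)^{n/m}E_{n-m}$.
The indicators decrease from step to step, even if the errors do not. So \eqref{eq:lower}, \eqref{eq:reliable} and Lemma~\ref{lem:efficient} below give
\[
 \|e_n\|_K\le2\eps_n\le(\kappa M)^C\eta_n(z_{n+1})\le(\kappa M)^C\eta_k(z_{n+1})\le(\kappa M)^C\eps_k .
\]
This proves \eqref{eq:each}.
\end{proof}

\begin{lemma}\label{lem:efficient}
If $X$ is $N$-dense and $k<N$, then $\eta_k(x)\le C\kappa^4N^6\sqrt M\,\eps_k$ for all $x\in X_k$.
\end{lemma}

\begin{proof}
Let $w$, $d$, $q$, $L$, $\rho$, $H$ belong to step $k$, and put $F(\zeta):=(\zeta-z_0)L(\zeta)$.
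The product rule for divided differences gives
\[
 F[\zeta,x]=(x-z_0)\,d(x)\,f[\zeta,x]+\sum_{j=1}^kw_j\,\frac{z_0-z_j}{x-z_j}\,f[\zeta,z_j].
\]
By \eqref{eq:geometry} and the maximum principle, it follows that
\[
 \eta_k(x)\le\frac{\|xF[\cdot,x]\|_\Gamma}{|(x-z_0)d(x)|}\le\frac C\theta\,\frac{\|F\|_\Gamma}{|(x-z_0)d(x)|}.
\]
The function $1/((\zeta-z_0)d(\zeta))=\omega_{Z_k\setminus\{z_0\}}(\zeta)/q(\zeta)$ is holomorphic near $U$ and equals $e_k/F$ on $\Gamma$.
The maximum principle and \eqref{eq:lower} thus give
\[
 \eta_k(x)\le\frac C\theta\,\frac{\max_\Gamma|F|}{\min_\Gamma|F|}\,\eps_k .
\]
We bound the ratio of maximum to minimum separately for the three factors of $F=(\zeta-z_0)H\rho$.
For $\zeta-z_0$ it is at most $C\kappa/\theta$ by \eqref{eq:geometry}. For $H$ it is at most $C\kappa$ by \eqref{eq:stieltjes}.
For $\rho\in\mc E_N$, Lemma~\ref{lem:norming} and \eqref{eq:stable1} give $\|\rho\|_\Gamma\le C\|\rho\|_{X_k}\le C\kappa^2\theta^{-1}\sqrt M\min_\Gamma|\rho|$.
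\end{proof}

\subsection{Proofs of Theorem \ref{thm:branch} and Corollary \ref{cor:stahl}}

To remove the powers of $\kappa$, we give up a bounded number of support points on each dyadic scale and use them to localize Lemma~\ref{lem:repr}.

\begin{proof}[Proof of Theorem \ref{thm:branch}]
We call the intervals $[2^i,2^{i+1})$, $i\in\mathbb Z$, \emph{shells}. At most $3\log_2\kappa$ of them meet $K$.
Let $B\ge5$ be the integer from Lemma~\ref{lem:poles} below.
A step $n<N$ is called \emph{good} if the shell of $z_{n+1}$ already contains at least $B$ points of $Z_n$.
With $B_\gamma:=3B/\log2$, at most $D$ steps are not good.
Let $n_0<\dots<n_{J-1}$ be the first $J:=N-D$ good steps. Then $n_j\le j+D$.

We apply Theorem~\ref{thm:abstract} with $\mathsf e_j=e_{n_j}$ and $x_j=z_{n_j+1}$. Only the first assumption needs a new argument.
Let $n=n_j$ and $x=x_j$, and let $Z^\circ\subset Z_n$ consist of the first five support points in the shell of $x$.
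None of these was selected in a good step, so $x_i\in Z_n\setminus Z^\circ$ for all $i<j$.
The distance in Lemma~\ref{lem:repr} is therefore at most $\eta_j(x)$.
Since $Z^\circ\subset[x/2,2x]$, we get from \eqref{eq:geometry} that
\[
 \Big|\frac{\zeta v(\zeta)}{xv(x)}\Big|\le\frac{|\zeta|^3}{x^3}\Big(\frac{Cx}{\theta(|\zeta|+x)}\Big)^5\le\frac C{\theta^5\,\chi(x,|\zeta|)^2}\qquad(\zeta\in\Gamma).
\]
By Lemma~\ref{lem:poles}, $r_n$ has two poles in $[-2x,-x/2]$. So \eqref{eq:stable2} applies, and the factors $\chi(x,|\zeta|)^2$ cancel.
Reliability thus holds with $\Lambda=CN^{12}\sqrt M\log\kappa$.
As $N\le M$ and $\log\kappa\le M$, Theorem~\ref{thm:abstract} and Lemma~\ref{lem:majorant} give
\[
 \prod_{j<J}\eps_{n_j}\le M^{CN}\prod_{j<J}E_j\le M^{CN}\,E_0^{\,D}\Big(\prod_{j=D}^{J-m-1}E_j\Big)E_{J-m}^{\,m}.
\]
Here we used $D\le J-m$.
On the left we apply \eqref{eq:lower}. Each of the first $J-m-D$ factors satisfies $\eps_{n_j}\ge E_{j+D}/2$, and each of the last $m+D$ is at least $\frac12\min_{n<N}\|e_n\|_K$.
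The product in parentheses cancels, and \eqref{eq:branch} follows.
\end{proof}

\begin{lemma}\label{lem:poles}
For every $\gamma>0$ there is an integer $B\ge5$ with the following property.
Let $s>0$, let $f$ be a Markov function with $\d\mu\ge\gamma tf'(t)\,\d t$ on $[s,2s]$, and let $r$ be as in Proposition~\ref{prop:pade}.
If $r=f$ at $B$ distinct points of $[s,2s]$, then $r$ has at least two poles in $(-2s,-s)$.
\end{lemma}

\begin{proof}
The hypothesis is invariant under dilations and under multiplication of $f$ by a positive constant. So we may assume $s=1$ and $f'(1)=1$.
Write $r[x,y]=\int(x+t)^{-1}(y+t)^{-1}\d\mu_r(t)$ with $\mu_r=\sum_ic_i\delta_{t_i}\ge0$.
Regard $\sigma_f:=(1+t)^{-2}\mu$ and $\sigma_r:=(1+t)^{-2}\mu_r$ as measures on the compact space $[0,\infty]$.
The first has mass one, and its restriction to $[1,2]$ dominates $c\gamma$ times Lebesgue measure.
The second has mass $r'(1)\le4r[z,z']=4f[z,z']\le4$, where $z,z'\in[1,2]$ are two interpolation points.

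Suppose the claim fails for every $B$.
Along a subsequence of counterexamples, $\sigma_r$ vanishes on a fixed one of the intervals $(1,\frac32)$ and $(\frac32,2)$, and both measures converge weakly. The two limits differ on that interval.
On the other hand,
\[
 f'(x)-r'(x)=\int\Big(\frac{1+t}{x+t}\Big)^2\d(\sigma_f-\sigma_r)(t)
\]
converges locally uniformly in $\bbC\setminus(-\infty,0]$, and by Rolle's theorem it has at least $B-1$ zeros in $[1,2]$.
By Hurwitz's theorem its limit vanishes identically.
Differentiating at $x=1$ shows that the two limit measures have the same integrals against $(1+t)^{-k}$ for all $k\ge0$.
So they coincide, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stahl}]
Implied constants depend on $\alpha$ and $A_0$.
For $K=[a,1]$ we have $D=O(\sqrt N)$ and $E_0\le1$, and Theorem~\ref{thm:stahl} gives $\log E_j\le-2\pi\sqrt{\alpha j}+O(1)$.
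Take $m=\lceil N^{3/4}\sqrt{\log N}\rceil$. By \eqref{eq:branch}, some $n<N$ satisfies
\begin{align*}
 \log\|e_n\|_K&\le-\frac m{m+D}\,2\pi\sqrt{\alpha(N-m-D)}+O\Big(\frac{N\log N}m\Big)\\
 &\le-2\pi\sqrt{\alpha N}+O\big(N^{1/4}\sqrt{\log N}\big).
\end{align*}
On $(0,a)$ the $2n+1$ linear factors of $\omega_{Z_n}\omega_Y$ in \eqref{eq:error} are negative, so $r_n>f\ge0$ there. Also, $r_n$ is increasing on $[0,\infty)$.
Hence $\|e_n\|_{[0,a]}\le r_n(a)\le a^\alpha+\|e_n\|_K$, and $a^\alpha\le e^{-2\pi\sqrt{\alpha N}}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:counter}}

\begin{proof}
Take $K$, $f$, the points $z_n$, $y_n$ and the interpolants $p_n/q_n$ from Lemma~\ref{lem:fraction} below.
Let $w^{(n)}$ be the unit weight vector that represents $p_n/q_n$ with support points $z_0,\dots,z_n$.

We first check that $w^{(n)}$ spans the kernel of the matrix $(f[y_i,z_j])_{1\le i\le n,\,0\le j\le n}$.
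By \eqref{eq:bary}, kernel vectors correspond to pairs $p,q\in\mc P_n$ for which $fq-p$ vanishes at $z_0,\dots,z_n,y_1,\dots,y_n$.
For such a pair, $pq_n-p_nq\in\mc P_{2n}$ has $2n+1$ zeros and vanishes.
Since $p_n/q_n$ has degree exactly $n$, the pair is a multiple of $(p_n,q_n)$.

For a large integer $P$, let $X$ consist of $X^0$, of $z_0,\dots,z_{N+1}$, and, for each $i=1,\dots,N$, of $P^{N+1-i}$ further points of $K$ within $P^{-N-1}$ of $y_i$.
As $P\to\infty$, the mean of $f$ over $X$ tends to $f(y_1)$.
By part (i) of the lemma, both initializations then select $z_0$, and the next support point is $z_1$.

Let $1\le n\le N$, and suppose that the support points are $z_0,\dots,z_n$ for all large $P$. Uniformly for unit vectors $w$,
\[
 P^{n-N-1}\|Aw\|_2^2=\sum_{i=1}^nP^{n-i}\Big(\sum_{j=0}^nw_jf[y_i,z_j]\Big)^2+O(1/P).
\]
The sum vanishes for $w=w^{(n)}$, so it is $O(1/P)$ for every minimizer. Hence the minimizers converge to $w^{(n)}$, up to sign.
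After scaling, the numerator and denominator of $r_n$ therefore converge to $p_n$ and $q_n$.

By part (ii) of the lemma, for large $P$ the function $r_n$ has a real pole close to $z_{n+1}$, and $|e_n(z_{n+1})|\to\infty$.
All other points of $X$ keep a fixed distance from $z_{n+1}$, so $e_n$ stays bounded on them.
Thus, for large $P$, the next support point is $z_{n+1}$ and $\eps_n\ge N$. Induction over $n$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:fraction}
There are a compact interval $K$, a real analytic $f$ on $K$, pairwise distinct points $(z_n)_{n\ge0}$, $(y_n)_{n\ge1}$ in $K$, and real $p_n,q_n\in\mc P_n$ such that:
\begin{enumerate}
\item[(i)] $z_0$ is the unique minimizer and $z_1$ the unique maximizer of $f$ on $K$, $f(z_1)=0$, and $f(y_1)>f(z_0)/2$;
\item[(ii)] for $n\ge1$, the quotient $p_n/q_n$ has degree exactly $n$ and interpolates $f$ at $z_0,\dots,z_n$ and $y_1,\dots,y_n$. Its only pole in $K$ is $z_{n+1}$, which is simple and lies in the interior of $K$.
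\end{enumerate}
\end{lemma}

\begin{proof}
We perturb a continued fraction of period two whose denominators vanish alternately at $-1$ and $1$.

\paragraph{Step 1: the periodic model}
Put $s_n:=(-1)^{n+1}$ and $v_n(x):=1-s_nx$, so that $v_n+v_{n+1}=2$. Define
\[
 \Phi_n(x,\sigma):=v_{n+1}(x)+\frac{v_n(x)^2}{2\sigma},\qquad I_n(x):=\big[\max\{v_n(x),1\},\,2\big].
\]
For $x\in[-1,1]$ and $\sigma\in I_n(x)$ we have $|\partial_\sigma\Phi_n|\le\frac12$ and
\[
 \max\{v_{n+1},1\}\le v_{n+1}+\tfrac14v_n^2\le\Phi_n\le v_{n+1}+\tfrac12v_n\le2,
\]
that is, $\Phi_n(x,\sigma)\in I_{n+1}(x)$.
For $x\in\bbC$ let $\hat x$ be the nearest point of $[-1,1]$, and let $B_n(x)$ be the closed complex $\xi$-neighborhood of $I_n(\hat x)$.
We choose first $\xi\in(0,\frac12)$ and then $\xi'\in(0,\xi)$ so small that, with $\Omega:=\{x\colon|x-\hat x|\le\xi'\}$,
\begin{equation}\label{eq:tube}
 |\partial_\sigma\Phi_n(x,\sigma)|\le\tfrac35,\qquad\dist\big(\Phi_n(x,\sigma),I_{n+1}(\hat x)\big)\le\tfrac45\xi\qquad(x\in\Omega,\ \sigma\in B_n(x)).
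\end{equation}
Note that $\operatorname{Re}\sigma\ge\frac12$ on $B_n(x)$. We set $K:=[-1,1+\xi'/2]$.

\paragraph{Step 2: placing the poles}
For small $\delta>0$ and a parameter $\tau\in[\frac12,3]$ let
\[
 z_0:=-1,\quad z_1:=1,\quad y_1:=1+\delta\tau,\qquad z_n:=s_n\Big(1-\frac{2\delta}n\Big),\quad y_n:=s_n\Big(1-\frac{2\delta}{n+1}\Big)\quad(n\ge2).
\]
These points are pairwise distinct and lie in $K$. Below, $O(\delta)$ is uniform in $n$, $\tau$ and $x\in\Omega$. Put
\[
 u_n(x):=s_n(z_{n+2}-x)=v_n+O(\delta),\qquad b_n(x):=\tfrac12(x-z_n)(x-y_n)=\tfrac12v_n^2+O(\delta).
\]
Starting from $(p_0,q_0):=(0,1)$, $\ell_0:=u_0$ and $(p_1,q_1):=(x+1,\ell_0)$, we define
\begin{equation}\label{eq:rec}
 (p_{n+1},q_{n+1}):=\ell_n\,(p_n,q_n)+b_n\,(p_{n-1},q_{n-1}),\qquad
 \ell_n:=u_n-\frac{b_nq_{n-1}}{q_n}(z_{n+2})\qquad(n\ge1).
\end{equation}
This choice of $\ell_n$ forces $q_{n+1}(z_{n+2})=0$. So $q_n=u_{n-1}Q_n$ with polynomials $Q_n$, and $Q_1=1$.

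We claim that, for small $\delta$, the recursion is well defined, $\ell_n=v_n+O(\delta)$, and $\sigma_n:=Q_n/Q_{n-1}$ satisfies $\sigma_n(x)\in B_n(x)$ for all $n\ge2$ and $x\in\Omega$. In particular, no $Q_n$ vanishes in $\Omega$.

Since $u_0(z_3)=2+O(\delta)$ and $b_1(z_3)=O(\delta)$, we have $\ell_1=v_1+O(\delta)$.
On $\partial\Omega$ we have $|v_n|\ge\xi'$, and so
\[
 \sigma_2=(\ell_1u_0+b_1)/u_1=1+v_0/2+O(\delta)
\]
there. By the maximum principle the same holds in $\Omega$. As $1+v_0(\hat x)/2\in I_2(\hat x)$, we get $\sigma_2(x)\in B_2(x)$.

Suppose the claim holds up to $\sigma_n$.
Then $q_{n-1}/q_n=u_{n-2}/(u_{n-1}\sigma_n)$ is $O(\delta)$ at $z_{n+2}$, so $\ell_n=v_n+O(\delta)$. On $\partial\Omega$,
\[
 \sigma_{n+1}=\frac{\ell_nu_{n-1}+b_nu_{n-2}/\sigma_n}{u_n}=\Phi_n(x,\sigma_n)+O(\delta).
\]
Both $\sigma_{n+1}$ and $\Phi_n(x,\sigma_n)$ are holomorphic on $\Omega$, so this estimate extends to $\Omega$.
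By \eqref{eq:tube}, $\sigma_{n+1}(x)\in B_{n+1}(x)$ if $\delta$ is below a threshold independent of $n$ and $\tau$. This proves the claim.

Thus, for $n\ge1$, the only zero of $q_n$ in $\Omega$ is the simple zero $z_{n+1}$. From \eqref{eq:rec},
\[
 p_nq_{n-1}-p_{n-1}q_n=(-1)^{n-1}(x-z_0)\,b_1\cdots b_{n-1}.
\]
The right-hand side has degree $2n-1$ and has no zero in common with $q_n$.
Hence $p_n$ and $q_n$ are coprime, and $p_n/q_n$ has degree exactly $n$.

\paragraph{Step 3: the function}
On $B_{n+1}(x)$, the map $\Psi_n(\sigma):=\ell_n+b_{n+1}/\sigma$ and its derivative differ by $O(\delta)$ from $\Phi_{n+1}(x,\cdot)$ and its derivative.
By \eqref{eq:tube}, for small $\delta$ it maps the convex set $B_{n+1}(x)$ into $B_{n+2}(x)=B_n(x)$ with Lipschitz constant at most $\frac23$.
All these sets contain the point $2$. Therefore
\[
 T_n(x):=\lim_{k\to\infty}\Psi_n\circ\dots\circ\Psi_k(2)\in B_n(x)
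\]
exists uniformly in $x\in\Omega$ and $\tau$.
It is holomorphic in the interior of $\Omega$, positive on $K$, and continuous in $\tau$, and it satisfies $T_n=\ell_n+b_{n+1}/T_{n+1}$.
We set $f:=(x+1)/T_0$. Induction with \eqref{eq:rec} gives
\[
 fq_n-p_n=(-1)^n\,\frac{(x-z_0)\,b_1\cdots b_n}{T_0\cdots T_n},
\]
which completes the proof of (ii).

\paragraph{Step 4: the extreme points}
We have $f(-1)=0$ and $f>0$ elsewhere on $K$, so $z_0$ is the unique minimizer.
From $T_0=x+1-\delta+b_1/T_1$ we compute
\[
 T_0(1)^2f'(1)=T_0(1)-2T_0'(1)=\delta\Big(\frac\tau{T_1(1)}-1\Big).
\]
The continuous map $\tau\mapsto T_1(1)$ sends $[\frac12,3]$ into itself. We let $\tau$ be a fixed point, so that $f'(1)=0$.

As $\delta\to0$, the contraction property shows that the $T_n$ converge uniformly on $\Omega$ to the functions $\bar T_n$ obtained from the maps $\Phi_{n+1}$ in place of $\Psi_n$.
Hence $f$ converges in $C^2(K)$ to
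\[
 \bar f=\frac{v_0}{\bar T_0}=1-\frac{(1-x)^2}{2\bar T_0\bar T_1}.
\]
This function has a unique, nondegenerate maximum at $x=1$.
Since $f'(1)=0$, the same is true of $f$ for small $\delta$, and also $f(y_1)>f(1)/2$.
We fix such a $\delta$. Replacing $f$ by $f-f(1)$ and $p_n$ by $p_n-f(1)q_n$ gives (i) and preserves (ii).
\end{proof}

\section{Conclusions}\label{sec:conclusions}

For Markov functions on an interval, the unmodified AAA algorithm is near-best in the sense of Theorems~\ref{thm:markov} and~\ref{thm:branch}.
It reproduces the exponent of best approximation, both for geometric convergence and for the root-exponential convergence to $x^\alpha$.
This meets the challenge posed in \cite{NT25} for this class of functions.
For general analytic functions, no convergence guarantee can hold uniformly over all sufficiently fine sample sets.

Several questions remain open.
We do not know whether AAA is near-best for all analytic functions on equispaced or Chebyshev grids, or whether it is near-best when applied directly to $|x|$ on $[-1,1]$.
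Theorem~\ref{thm:abstract} is available in those cases, but our proof of reliability depends on the positivity of $\mu$.
Near a branch point we control the best of the first $N$ iterates, and it would be natural to extend the bound to every iterate.
Finally, the continuum algorithm of \cite{DNT24} changes its sample set in each step and would need a separate analysis.

\begin{thebibliography}{BPRR19}
\small

\bibitem[AA86]{AA86}
A.~C. Antoulas and B.~D.~O. Anderson, \emph{On the scalar rational interpolation problem}, IMA J. Math. Control Inform. \textbf{3} (1986), 61--88.

\bibitem[BCD$^+$11]{BCD11}
P.~Binev, A.~Cohen, W.~Dahmen, R.~DeVore, G.~Petrova, and P.~Wojtaszczyk, \emph{Convergence rates for greedy algorithms in reduced basis methods}, SIAM J. Math. Anal. \textbf{43} (2011), 1457--1472.

\bibitem[BPRR19]{BPRR19}
A.~Bespalov, D.~Praetorius, L.~Rocchi, and M.~Ruggeri, \emph{Convergence of adaptive stochastic Galerkin FEM}, SIAM J. Numer. Anal. \textbf{57} (2019), 2359--2382.

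\bibitem[Bus02]{Bus02}
V.~I. Buslaev, \emph{On the Baker--Gammel--Wills conjecture in the theory of Pad\'e approximants}, Sb. Math. \textbf{193} (2002), 811--823.

\bibitem[DNT24]{DNT24}
T.~A. Driscoll, Y.~Nakatsukasa, and L.~N. Trefethen, \emph{AAA rational approximation on a continuum}, SIAM J. Sci. Comput. \textbf{46} (2024), A929--A952.

\bibitem[DPW13]{DPW13}
R.~DeVore, G.~Petrova, and P.~Wojtaszczyk, \emph{Greedy algorithms for reduced bases in Banach spaces}, Constr. Approx. \textbf{37} (2013), 455--466.

\bibitem[DY26]{DY26}
S.~A. Denisov and M.~L. Yattselev, \emph{On AAA approximants on an interval to Nevanlinna--Pick functions and P\'olya frequency series}, arXiv:2608.24611, 2026.

\bibitem[EEST22]{EEST22}
M.~Eigel, O.~Ernst, B.~Sprungk, and L.~Tamellini, \emph{On the convergence of adaptive stochastic collocation for elliptic partial differential equations with affine diffusion}, SIAM J. Numer. Anal. \textbf{60} (2022), 659--687; arXiv:2008.07186.

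\bibitem[GL78]{GL78}
A.~A. Gonchar and G.~L\'opez Lagomasino, \emph{On Markov's theorem for multipoint Pad\'e approximants}, Math. USSR-Sb. \textbf{34} (1978), 449--459.

\bibitem[Huy26]{Huy26}
D.~Huybrechs, \emph{How different is rational approximation from piecewise polynomial approximation?}, arXiv:2608.11120, 2026.

\bibitem[Lub03]{Lub03}
D.~S. Lubinsky, \emph{Rogers--Ramanujan and the Baker--Gammel--Wills (Pad\'e) conjecture}, Ann. of Math. \textbf{157} (2003), 847--889.

\bibitem[New64]{New64}
D.~J. Newman, \emph{Rational approximation to $|x|$}, Michigan Math. J. \textbf{11} (1964), 11--14.

\bibitem[NST18]{NST18}
Y.~Nakatsukasa, O.~S\`ete, and L.~N. Trefethen, \emph{The AAA algorithm for rational approximation}, SIAM J. Sci. Comput. \textbf{40} (2018), A1494--A1522.

\bibitem[NT25]{NT25}
Y.~Nakatsukasa and L.~N. Trefethen, \emph{Applications of AAA rational approximation}, arXiv:2510.16237, 2025.

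\bibitem[Pin10]{Pin10}
A.~Pinkus, \emph{Totally Positive Matrices}, Cambridge University Press, 2010.

\bibitem[ST92]{ST92}
H.~Stahl and V.~Totik, \emph{General Orthogonal Polynomials}, Cambridge University Press, 1992.

\bibitem[Sta03]{Sta03}
H.~Stahl, \emph{Best uniform rational approximation of $x^\alpha$ on $[0,1]$}, Acta Math. \textbf{190} (2003), 241--306.

\bibitem[Sze75]{Sze75}
G.~Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., American Mathematical Society, 1975.

\end{thebibliography}
\end{document}
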